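# Uniqueness of the infinite cluster in Bernoulli line percolation and in the vacant set of Poisson cylinders

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the vacant set of Poisson cylinders in $\mathbb R^d$, $d\ge3$, has almost surely at most one unbounded component, at every intensity. We also prove that Bernoulli line percolation on $\mathbb Z^d$ has almost surely at most one infinite cluster, except in the degenerate case where lines are removed in exactly one direction. This answers questions of Alves and Teixeira and of Hilário and Sidoravicius. As in Teixeira's uniqueness theorem for random interlacements, finite energy is replaced by a surgery on the finitely many Poisson objects that meet a ball. Our surgery produces two non-parallel pivotal obstacles instead of a trifurcation, and we show that this configuration has probability zero.

## 1. Introduction

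### The models and previous results

Let $d\ge3$.

**Bernoulli line percolation.** Fix $\mathbf p\in(0,1]^d$. Each line of $\mathbb Z^d$ parallel to $e_i$ is removed with probability $1-p_i$, independently of all other lines. A site is vacant if it lies on no removed line. Clusters are nearest-neighbour components of vacant sites.

The model was introduced by Kantor [K]. Hilário and Sidoravicius [HS] proved that it has a phase transition and that the number of infinite clusters is almost surely $0$, $1$ or $\infty$. They asked whether the infinite cluster is unique [HS, Problem 3], and conjectured that it is, at least when the $p_i$ are close to $1$. The question is recorded as open in the 2026 paper [PS].

**Poisson cylinders.** Fix $u>0$ and a probability measure $\varphi$ on the space of unoriented directions in $\mathbb R^d$. Take a Poisson process of lines $y+\mathbb Re$, $y\in e^\perp$, with intensity $u\,\varphi(de)\,\mathrm{Leb}_{e^\perp}(dy)$. The vacant set is the complement of the union of the closed cylinders of radius $1$ around these lines.

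Uniform $\varphi$ gives the *isotropic* model of Tykesson and Windisch [TW]. Its critical intensity $u_*$ is positive and finite [TW, HST]. Alves and Teixeira proved a decoupling inequality for this model. Their first open problem [AT, Section 1, problem (a)] asks whether the unbounded vacant component is unique for small $u$.

To my knowledge, uniqueness was not known in either model in any non-trivial part of the percolative phase.

### New results

**Theorem 1.** Consider Bernoulli line percolation with $d\ge3$ and $\mathbf p\in(0,1]^d$. If exactly one $p_i$ is smaller than $1$, there are almost surely infinitely many infinite clusters. In every other case there is almost surely at most one.

**Theorem 2.** Let $d\ge3$ and $u>0$, and suppose that $\varphi$ is not a point mass. Then the vacant set of Poisson cylinders has almost surely at most one unbounded component. In particular, this holds for the isotropic model at every intensity, including $u_*$.

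Let $\theta$ be the probability that the origin lies in an infinite cluster, respectively an unbounded vacant component.

**Corollary 3.** In Bernoulli line percolation, $\theta$ is continuous on the interior of $\{\mathbf p\in(0,1)^d:\theta(\mathbf p)>0\}$. In the isotropic cylinder model, $\theta$ is continuous on $[0,u_*)$.

Both theorems follow from Theorem 4 below, which concerns general Poisson processes of tubes.

### The method

These models lack the finite energy property required by the Burton–Keane argument [BK]. Teixeira [T] overcame the same difficulty for random interlacements by working with the underlying Poisson process. He modifies the finitely many trajectories that meet a box, in a way that respects null sets, and so builds a local structure that a counting argument forbids. Mu and Sapozhnikov [MS] developed this approach further.

We also modify finitely many obstacles, but straight lines cannot be rerouted inside a box. We can delete them, at the price of changing the vacant set arbitrarily far away, and this spoils the construction of a trifurcation. We therefore aim at a different structure. We delete obstacles for as long as two given unbounded components stay distinct. What remains is a *joint*: two non-parallel obstacles, the removal of either of which merges the two components.

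Joints are excluded by comparing two estimates.

* Along a length $t$ of a typical obstacle, only $O(\sqrt t)$ distinct unbounded components take part in joints. This is a variant of the argument of Aizenman, Kesten and Newman [AKN] and of Gandolfi, Grimmett and Russo [GGR]. So a component that occurs at one joint typically recurs at order $\sqrt t$ or more joints within distance $t$ on the same obstacle.
* Each of these joints supplies a transversal obstacle that influences the size of the component. The sum of the squared influences is bounded, by Bessel's inequality.

The estimates are compatible at any single scale. However, the first forces influences of order $t^{-1/2}$ at every distance $t$, and $\sum_t 1/t=\infty$.

## 2. Poisson tubes

Write $B(x,r)$ for the open Euclidean ball. The balls $B_z=B(z,\sqrt d)$, $z\in\mathbb Z^d$, cover $\mathbb R^d$.

Fix $\rho<\infty$. A *tube* is a closed set $T\subset\mathbb R^d$ together with a line, its *axis*, such that every point of $T$ is within distance $\rho$ of the axis. Directions of tubes, and angles between tubes, are those of their unoriented axes.

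Let $\mathbb T$ be a Borel family of tubes that is closed under translation by $\mathbb Z^d$, and let $\nu$ be a measure on $\mathbb T$. Write $[G]=\{T\in\mathbb T:T\cap G\ne\emptyset\}$. We make two assumptions.

**(A1)** The measure $\nu$ is $\mathbb Z^d$-invariant, and $\kappa:=\nu([B_0])<\infty$.

**(A2)** There is $A\ge1$ such that, for every open ball $U$, every $z\in\mathbb Z^d$ and any $m\ge0$ tubes of $\mathbb T$, the set $(U\cap B_z)\setminus(T_1\cup\dots\cup T_m)$ has at most $A^{m+1}$ components.

A *configuration* $\omega$ is a multiset of tubes, only finitely many of which meet any bounded set. We write $\omega+T$ and $\omega-T$ for adding and removing one copy of $T$. The vacant set
$$V(\omega)=\mathbb R^d\setminus\bigcup_{T\in\omega}T$$
is open. Its components are therefore open and path connected. They are determined by polygonal paths with rational vertices, which gives the measurability of the quantities used below. Let $\omega_e$ consist of the tubes of $\omega$ with direction $e$.

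Under $\mathbb P$, the configuration $\omega$ is a Poisson process of intensity $\nu$.

**Theorem 4.** Assume (A1) and (A2). Almost surely, whenever two points lie in distinct unbounded components of $V(\omega)$, there is a direction $e$ such that they lie in distinct components of $V(\omega_e)$.

We use four standard facts about Poisson processes; see [LP].

**Mecke's formula.** For measurable $h$ that is non-negative or integrable,
$$\mathbb E\sum_{T\in\omega}h(T,\omega-T)=\int\mathbb E\,h(T,\omega)\,\nu(dT).\tag{1}$$

**Deletion respects null sets.** If $\mathbb P(\mathcal N)=0$, then almost surely no configuration obtained from $\omega$ by deleting finitely many tubes lies in $\mathcal N$. For one deletion, apply (1) with $h(T,\omega)=\mathbf 1_{\mathcal N}(\omega)$. The general case follows by induction.

**Change of intensity.** Let $\mathbb E^\tau$ denote expectation at intensity $e^\tau\nu$. If $\nu(S)<\infty$ and $Y\ge0$ depends only on the restriction of $\omega$ to $S$, then
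$$\mathbb E\Big[Y\exp\big(\tau\,\omega(S)-(e^\tau-1)\nu(S)\big)\Big]=\mathbb E^\tau Y.\tag{2}$$

**Bessel's inequality.** If $0\le f\le1$ and $g(T)=\mathbb E[f(\omega)-f(\omega+T)]$, then
$$\int g^2\,d\nu\le1.\tag{3}$$
Indeed, for $\nu(S)<\infty$ put $X=\sum_{T\in\omega}\mathbf 1_S(T)g(T)-\int_Sg\,d\nu$. Then $\mathbb EX^2=\int_Sg^2d\nu$, and (1) gives $\mathbb E[fX]=-\int_Sg^2d\nu$. By Cauchy–Schwarz, $\int_Sg^2d\nu\le1$. Now let $S$ increase.

Constants $c,C\in(0,\infty)$ may change from line to line. They depend only on $d,\rho,\kappa,A$ and, in Section 4, on the parameter $R$ introduced there.

## 3. A tube separates few large components

Let $U=B(x,r)$ with $r\ge2$, and let $\Gamma=U\setminus B(x,r-1)$. Let $\mathcal K(\omega)$ be the set of components of $V(\omega)\cap U$ that meet $\Gamma$.

Each member of $\mathcal K(\omega+T)$ is contained in a unique member of $\mathcal K(\omega)$. For $K\in\mathcal K(\omega)$, let $n_T(K)$ be the number of members of $\mathcal K(\omega+T)$ contained in $K$. Put
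$$M_T(\omega)=\sum_{K\in\mathcal K(\omega)}n_T(K)\,\mathbf 1\{n_T(K)\ge2\}.$$

**Proposition 5.** We have $\displaystyle\int\mathbb E M_T\,\nu(dT)\le Cr^{d-1/2}$.

*Proof.* Let $F(\omega)=|\mathcal K(\omega)|$, and let $Z(K)=\{z\in\mathbb Z^d:B_z\cap K\neq\emptyset\}$.

*First moments.* By (A2), at most $A^{1+\omega([B_z])}$ members of $\mathcal K(\omega)$ meet $B_z$. This quantity has $\mathbb E^\tau$-expectation at most $C$ for $0\le\tau\le1$. At most $Cr^{d-1}$ of the balls $B_z$ meet $\Gamma$, and at most $Cr^d$ meet $U$. Hence
$$\mathbb E^\tau F\le Cr^{d-1}\quad(0\le\tau\le1),\qquad \mathbb E\sum_{K\in\mathcal K(\omega)}|Z(K)|\le Cr^d.\tag{4}$$

*Locality.* For finite $Z\subset\mathbb Z^d$, set
$$O_Z=\bigcup_{z\in Z}B_z,\qquad S_Z=[O_Z],\qquad Y_Z(\omega)=\#\{K\in\mathcal K(\omega):Z(K)=Z\}.$$
Then $F=\sum_ZY_Z$, where $Z$ ranges over a fixed finite family.

We claim that $Y_Z$ depends only on the restriction of $\omega$ to $S_Z$. Suppose that $\omega$ and $\omega'$ agree on $S_Z$, so that their vacant sets agree in $O_Z$. Let $K\in\mathcal K(\omega)$ have $Z(K)=Z$. Since the $B_z$ form an open cover, $\overline K\subset O_Z$. Therefore
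$$\overline K\cap V(\omega')\cap U=\overline K\cap V(\omega)\cap U=K.$$
Thus $K$ is a connected, open and relatively closed subset of $V(\omega')\cap U$, so $K\in\mathcal K(\omega')$. Exchanging $\omega$ and $\omega'$ proves the claim.

*The effect of one tube on $F$.* Put
$$H_1=\sum_Z\mathbb E[Y_Z\,\omega(S_Z)],\qquad H_0=\sum_Z\mathbb E[Y_Z]\,\nu(S_Z).$$
Both are finite by (A2). Since $\nu(S_Z)\le\kappa|Z|$, (4) gives $H_0\le Cr^d$. By locality and (1),
$$\int\mathbb E[F(\omega+T)-F(\omega)]\,\nu(dT)=\sum_Z\int_{S_Z}\mathbb E[Y_Z(\omega+T)-Y_Z(\omega)]\,\nu(dT)=H_1-H_0.\tag{5}$$

Apply (2) to each $Y_Z$, use the inequality $y\le e^y$, and sum over $Z$. For $0<\tau\le1$ this gives
$$\tau H_1-(e^\tau-1)H_0\le\mathbb E^\tau F\le Cr^{d-1}.$$
Since $e^\tau-1\le\tau+\tau^2$, the choice $\tau=r^{-1/2}$ yields
$$H_1-H_0\le\tau H_0+C\tau^{-1}r^{d-1}\le Cr^{d-1/2}.\tag{6}$$

*Conclusion.* Every integer $n\ge0$ satisfies $n\mathbf 1\{n\ge2\}\le2(n-1)+2\cdot\mathbf 1\{n=0\}$. Hence
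$$M_T(\omega)\le2\big(F(\omega+T)-F(\omega)\big)+2\,\#\{K\in\mathcal K(\omega):n_T(K)=0\}.$$
If $n_T(K)=0$, then $T$ contains the non-empty set $K\cap\Gamma$. For given $K$, such tubes have $\nu$-measure at most $\kappa$. After integration the last term therefore contributes at most $2\kappa\,\mathbb EF\le Cr^{d-1}$. The proposition follows from (5) and (6). ∎

## 4. Joints do not occur

Fix an integer $R\ge1$ and points $a,b\in B(0,R)$. For $z\in\mathbb Z^d$ put $a_z=a+z$ and $b_z=b+z$. Say that $z$ is *linked in* a configuration $\eta$ if a path in $V(\eta)\cap B(z,R)$ joins $a_z$ to $b_z$.

For a tube $T$, let $J_T=J_T(\omega)$ be the set of $z\in\mathbb Z^d$ with the following properties.

* **(J1)** The points $a_z$ and $b_z$ lie in distinct unbounded components of $V(\omega+T)$.
* **(J2)** The site $z$ is linked in $\omega$.
* **(J3)** There is $T'\in\omega$, making an angle at least $1/R$ with $T$, such that $z$ is linked in $\omega+T-T'$.

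These sites are the *joints* along $T$ in the configuration $\omega+T$. The conditions force both $T$ and $T'$ to meet $B(z,R)$.

For a non-negative function $X$ of $(T,\omega)$, write $\langle X\rangle=\int\mathbb EX\,\nu(dT)$. By (A1), the number
$$q=\big\langle\mathbf 1\{z\in J_T\}\big\rangle$$
is finite and does not depend on $z$.

**Proposition 6.** We have $q=0$.

*Proof.* Put $L=\sqrt d+R$.

**Step 1: few components take part in joints.** Let $Q\subset\mathbb Z^d$ be a cube of $t^d$ sites, $t\ge1$. Let $N_T(Q)$ be the number of components of $V(\omega+T)$ that contain $a_z$ or $b_z$ for some $z\in J_T\cap Q$. We claim that
$$\langle N_T(Q)\rangle\le Ct^{d-1/2}.\tag{7}$$

Let $U$ be a ball of radius $Lt$ centred at a site of $Q$. It contains $B(z,R)$ for every $z\in Q$. If $z\in J_T\cap Q$, then by (J1) the points $a_z,b_z$ lie in distinct members of $\mathcal K(\omega+T)$. By (J2), both members lie in the same member of $\mathcal K(\omega)$, so both are counted by $M_T$. Thus each component counted by $N_T(Q)$ contains a set counted by $M_T$. This gives $N_T(Q)\le M_T$, and (7) follows from Proposition 5.

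**Step 2: weights.** Fix $n\ge1$. Put $s=2^n$ and $\Lambda=\{0,\dots,s-1\}^d$. Define the sets
$$I_T=\{z\in\Lambda:T\cap B(z,R)\ne\emptyset\},\qquad W_T=\{a_z,b_z:z\in I_T\}.$$
They do not depend on $\omega$, and $J_T\cap\Lambda\subset I_T$. Every site of $I_T$ is within distance $R+\rho$ of the axis of $T$. Consequently, for $w\in\mathbb R^d$ and $t\ge1$,
$$|I_T\cap B(w,t)|\le Ct,\qquad |I_T|\le Cs.\tag{8}$$
Also, by (A1),
$$\int|W_T|\,\nu(dT)\le2s^d\,\nu([B(0,R)])\le Cs^d.\tag{9}$$

The *weight* of a set $D\subset\mathbb R^d$ is $|D\cap W_T|$. For $z\in J_T\cap\Lambda$, consider the two components of $V(\omega+T)$ containing $a_z$ and $b_z$. Both have weight at least $1$. Let $D_z$ be the one of smaller weight, choosing that of $a_z$ in case of a tie.

For $\lambda\in\{1,2,4,\dots\}$ put
$$J_T^\lambda=\{z\in J_T\cap\Lambda:\lambda\le|D_z\cap W_T|<2\lambda\},\qquad q_\lambda=s^{-d}\big\langle|J_T^\lambda|\big\rangle.$$
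Then $\sum_\lambda q_\lambda=q$, and only finitely many terms are non-zero. Finally, for $w\in W_T$ and $z\in I_T$, put
$$\alpha_T^\lambda(w,z)=\mathbb P\big(z\in J_T^\lambda,\ w\in D_z\big).$$

**Step 3: a square-sum bound.** We claim that, for all $T$, $\lambda$ and $w\in W_T$,
$$\sum_{z\in I_T}\alpha_T^\lambda(w,z)^2\le C.\tag{10}$$

Fix $T,\lambda,w$. Let $f(\omega)$ be the indicator that $w$ lies in a component of $V(\omega+T)$ of weight at least $2\lambda$. Adding tubes can only decrease $f$, so
$$g(T'):=\mathbb E[f(\omega)-f(\omega+T')]\ge0.$$
Let $\mathbb T_z$ be the set of tubes that meet $B(z,R)$ and make an angle at least $1/R$ with $T$.

Suppose that $z\in J_T^\lambda$ and $w\in D_z$. Then $f(\omega)=0$. Removing the tube $T'\in\mathbb T_z$ given by (J3) merges $D_z$ with another component, and both have weight at least $\lambda$. Hence $f(\omega-T')=1$. By monotonicity of $f$ and (1),
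$$\alpha_T^\lambda(w,z)\le\mathbb E\sum_{T'\in\omega}\mathbf 1_{\mathbb T_z}(T')\big(f(\omega-T')-f(\omega)\big)=\int_{\mathbb T_z}g\,d\nu.$$

The $(R+\rho)$-neighbourhoods of two lines at angle at least $1/R$ intersect in a set of diameter at most $C$. So each tube belongs to $\mathbb T_z$ for at most $C$ sites $z\in I_T$. Moreover $\nu(\mathbb T_z)\le C$. By Cauchy–Schwarz and (3),
$$\sum_{z\in I_T}\alpha_T^\lambda(w,z)^2\le C\sum_{z\in I_T}\int_{\mathbb T_z}g^2d\nu\le C\int g^2d\nu\le C.$$

**Step 4: choosing one weight class.** A point of $W_T$ equals $a_z$ or $b_z$ for at most two sites $z$. So a component of weight less than $2\lambda$ equals $D_z$ for at most $4\lambda$ sites $z$. This gives $|J_T^\lambda|\le4\lambda N_T(\Lambda)$, and by (7),
$$q_\lambda\le C\lambda/\sqrt s.\tag{11}$$

On the other hand, $\lambda|J_T^\lambda|\le\sum_{z\in J_T^\lambda}|D_z\cap W_T|$. Using Cauchy–Schwarz in $z$, together with (8), (9) and (10), we get
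$$\lambda q_\lambda s^d\le\int\sum_{w\in W_T}\sum_{z\in I_T}\alpha_T^\lambda(w,z)\,\nu(dT)\le Cs^d\sqrt s.$$
That is,
$$q_\lambda\le C\sqrt s/\lambda.\tag{12}$$

Since $\lambda$ runs over powers of two, (11) and (12) give $\sum_\lambda\sqrt{q_\lambda}\le C$, uniformly in $s$. Hence $q\le C\max_\lambda\sqrt{q_\lambda}$. We fix a value of $\lambda$, depending on $s$, for which
$$q_\lambda\ge cq^2,\tag{13}$$
and write $\alpha_T=\alpha_T^\lambda$.

**Step 5: a lower bound at every scale.** Let $t=2^k$ with $0\le k\le n$, and partition $\Lambda$ into $(s/t)^d$ cubes $Q$ of side $t$. Call $z,z'\in J_T^\lambda$ equivalent if they lie in the same cube and $D_z=D_{z'}$. There are at most $\sum_QN_T(Q)$ equivalence classes.

Let $P_T$ be the number of ordered equivalent pairs, including those with $z=z'$. By Cauchy–Schwarz,
$$|J_T^\lambda|\le P_T^{1/2}\Big(\sum_QN_T(Q)\Big)^{1/2}.$$
Integrate, apply Cauchy–Schwarz again, and use (7). This gives
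$$(q_\lambda s^d)^2\le\langle P_T\rangle\cdot Cs^dt^{-1/2}.$$
By (13), it follows that $\langle P_T\rangle\ge cq^4s^d\sqrt t$.

Given an equivalent pair $(z,z')$, let $w$ be whichever of $a_{z'},b_{z'}$ lies in $D_{z'}$. Then $w\in W_T\cap D_z$ and $|w-z|<Lt$. Each pair $(w,z)$ arises from at most two pairs $(z,z')$. Therefore, for every $0\le k\le n$,
$$\int\sum_{w\in W_T}\sum_{z\in I_T}\alpha_T(w,z)\,\mathbf 1\{|w-z|<L2^k\}\,\nu(dT)\ \ge\ cq^4s^d\,2^{k/2}.\tag{14}$$

**Step 6: summing over scales.** Define
$$\psi(w,z)=\sum_{k=0}^n2^{-k/2}\,\mathbf 1\{|w-z|<L2^k\}.$$
By (8), for every $w$,
$$\sum_{z\in I_T}\psi(w,z)^2\le C\sum_{k,l=0}^n2^{-(k+l)/2}\,2^{\min(k,l)}=C\sum_{k,l=0}^n2^{-|k-l|/2}\le C(n+1).\tag{15}$$
Multiply (14) by $2^{-k/2}$ and sum over $k$. Then apply Cauchy–Schwarz in $z$, using (10), (15) and (9):
$$cq^4s^d(n+1)\le\int\sum_{w\in W_T}\sum_{z\in I_T}\alpha_T(w,z)\,\psi(w,z)\,\nu(dT)\le Cs^d\sqrt{n+1}.$$
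So $q^4\le C/\sqrt{n+1}$. Neither $q$ nor $C$ depends on $n$, and hence $q=0$. ∎

## 5. The surgery: proof of Theorem 4

Let $\mathcal N$ be the set of configurations $\eta$ for which there are points $a,b\in\mathbb Q^d$ and non-parallel tubes $T,T'\in\eta$ such that:

* $a$ and $b$ lie in distinct unbounded components of $V(\eta)$;
* $a$ and $b$ are connected in $V(\eta-T)$, and also in $V(\eta-T')$.

Connecting paths are compact, and the angle between $T$ and $T'$ is positive. So in this situation $0\in J_T(\eta-T)$, with parameters $(a,b,R)$, for all large $R$. For each triple $(a,b,R)$, formula (1) and Proposition 6 give
$$\mathbb E\sum_{T\in\omega}\mathbf 1\{0\in J_T(\omega-T)\}=q=0.$$
There are countably many triples, so $\mathbb P(\mathcal N)=0$.

Now let $\omega$ be a configuration for which the conclusion of Theorem 4 fails. We show that deleting finitely many tubes from $\omega$ produces an element of $\mathcal N$. Since deletion respects null sets, this proves the theorem.

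There are points $a,b$ that lie in distinct unbounded components of $V(\omega)$ and are connected in $V(\omega_e)$ for every direction $e$. Moving them within their components of $V(\omega)$, we may assume that they are rational.

For each $e$, choose a path $\gamma_e$ from $a$ to $b$ in $V(\omega_e)$, taking the straight segment whenever possible. Only finitely many tubes meet that segment, so it is chosen for all but finitely many $e$. Hence a single ball $G$ contains all the paths $\gamma_e$.

Consider the configurations that are obtained from $\omega$ by deleting some tubes meeting $G$, and in which $a$ and $b$ are not connected. This family is finite and contains $\omega$. Let $\eta$ be a minimal member. Since $V(\eta)\supset V(\omega)$, the points $a,b$ lie in distinct unbounded components of $V(\eta)$. By minimality, they are connected in $V(\eta-T)$ for every $T\in\eta$ that meets $G$.

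Suppose that all tubes of $\eta$ meeting $G$ have a common direction $e$. (If there are no such tubes, take any $e$.) Then $\gamma_e\subset V(\eta)$, which is a contradiction. So two non-parallel tubes of $\eta$ meet $G$, and $\eta\in\mathcal N$. ∎

## 6. Application to the two models

### The assumptions

**Cylinders.** Assumption (A1) is immediate. For (A2) we use a theorem of Warren [W, Theorem 2]: the complement in $\mathbb R^d$ of the zero sets of $k\ge1$ polynomials of degree at most $2$ has at most $C_dk^d$ components. The set in (A2) is defined by $m+2$ strict quadratic inequalities. It is therefore a union of at most $C_d(m+2)^d$ such components.

**Lattice lines.** To a line $\ell$ of $\mathbb Z^d$ parallel to $e_i$, associate the tube $\ell+[-\frac12,\frac12]^d$ and give it $\nu$-mass $-\log p_i$. Declare $\ell$ removed if its tube occurs in $\omega$ at least once. This is Bernoulli line percolation, and (A1) holds.

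The set $V(\omega)$ is the complement of the closed unit cubes centred at the removed sites. Any such complement is a union of relatively open faces, of various dimensions, of the tiling by unit cubes. Each face meets $U\cap B_z$ in a convex set, and a bounded number of faces meet $B_z$. This gives (A2).

The components of $V(\omega)$ correspond to the lattice clusters. Indeed, the segment between two neighbouring vacant sites lies in $V(\omega)$. Conversely, for $y\in V(\omega)$ let $\sigma(y)$ be the set of sites whose closed unit cube contains $y$. This is a non-empty, nearest-neighbour connected set of vacant sites, and $\sigma(y')\subset\sigma(y)$ for $y'$ near $y$. So the cluster containing $\sigma(y)$ is constant on each component of $V(\omega)$. It follows that two vacant sites lie in the same cluster exactly when they lie in the same component, and that the cluster is infinite exactly when the component is unbounded.

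### Walls

**Lemma 7.** In either model, fix a unit vector $e$, which in the lattice case is a coordinate vector. Suppose that the tubes not parallel to $e$ have positive $\nu$-measure. Then almost surely every unbounded component of $V(\omega)$ has unbounded orthogonal projection onto $e^\perp$.

*Proof.* The lattice case is essentially in [HS, Section 3]; the following argument covers both models.

Choose $\delta>0$ such that the set $\mathbb T'$ of tubes at angle at least $\delta$ from $e$ has positive measure. Let $\Delta$ be the closed ball of integer radius $m$ about the origin in $e^\perp$.

With positive probability, the tubes of $\omega$ in $\mathbb T'$ cover $\Delta$. In the lattice case, finitely many tubes of one direction $e_j\ne e$ with $p_j<1$ suffice. In the cylinder case, cover $\Delta$ by finitely many balls of radius $1/2$. Each ball is contained in every cylinder whose axis meets it, and such cylinders form a subset of $\mathbb T'$ of positive measure after intersecting with $\mathbb T'$. With positive probability $\omega$ contains a cylinder from each of these finitely many sets.

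If the integer $k$ is large, no tube of $\mathbb T'$ meets two of the discs $\Delta+jke$, $j\in\mathbb Z$. The events that these discs are covered by tubes of $\omega$ in $\mathbb T'$ are then independent and have the same positive probability. Almost surely they occur for infinitely many positive $j$ and infinitely many negative $j$. In that case any component whose projection lies in $\Delta$ is trapped between two covered discs, and so is bounded. This holds almost surely for all $m$ simultaneously. ∎

### Proof of Theorem 1

If all $p_i$ equal $1$, there is nothing to prove. If exactly one $p_i$ is smaller than $1$, the vacant set is the product of $\mathbb Z$ with a Bernoulli site percolation on $\mathbb Z^{d-1}$ of parameter $p_i\in(0,1)$. That percolation has infinitely many isolated open sites, and each gives an infinite cluster.

Now suppose that at least two parameters are smaller than $1$. For each $i$, the set $V(\omega_{e_i})$ is invariant under translation along $e_i$. Its cross-section represents Bernoulli site percolation on $\mathbb Z^{d-1}$, which has almost surely at most one infinite cluster [AKN, BK]. So $V(\omega_{e_i})$ has at most one component with unbounded projection onto $e_i^\perp$.

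Lemma 7 applies to every $e_i$. Hence, almost surely, for each $i$ all unbounded components of $V(\omega)$ lie in a single component of $V(\omega_{e_i})$. For any other direction $e$, we have $V(\omega_e)=\mathbb R^d$. By Theorem 4, $V(\omega)$ has at most one unbounded component. ∎

### Proof of Theorem 2

By (1), almost surely no two cylinders of $\omega$ share a direction that is not an atom of $\varphi$. So, simultaneously for all directions $e$ that are not atoms, $\omega_e$ has at most one cylinder. Since $d\ge3$, the set $V(\omega_e)$ is then connected.

Let $e$ be one of the countably many atoms of $\varphi$. Then $V(\omega_e)$ is the product of $\mathbb Re$ with the vacant set of a Poisson Boolean model of unit balls in $e^\perp\cong\mathbb R^{d-1}$. By Meester and Roy [MR], that vacant set has almost surely at most one unbounded component. Since $\varphi$ is not a point mass, Lemma 7 applies to $e$. So almost surely all unbounded components of $V(\omega)$ lie in a single component of $V(\omega_e)$.

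Thus, almost surely, no single direction separates two unbounded components of $V(\omega)$. By Theorem 4 there is at most one such component. ∎

### Proof of Corollary 3

We use the argument of van den Berg and Keane [vdBK], as in [T].

The probability that the origin is connected to $\partial B(0,m)$ is continuous in the parameters, because the event depends on a part of the Poisson process of finite intensity. These probabilities decrease to $\theta$ as $m\to\infty$. So $\theta$ is upper semicontinuous.

For lower semicontinuity, fix a parameter as in the statement and let $\nu$ be its intensity. Let $\mu$ be the counting measure on lattice tubes, respectively the isotropic cylinder intensity at $u=1$. Let $(\omega^\delta)_{\delta\ge0}$ be the usual increasing coupling of Poisson processes with intensities $\nu+\delta\mu$.

For some $\varepsilon>0$, the intensity $\nu+\varepsilon\mu$ has $\theta>0$. By ergodicity [HS, TW], $V(\omega^\varepsilon)$ has almost surely an unbounded component $D$.

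Suppose that the origin lies in an unbounded component of $V(\omega^0)$. By uniqueness (which is trivial when $u=0$), a compact path in $V(\omega^0)$ joins the origin to $D$. Only finitely many tubes of $\omega^\varepsilon$ meet this path, and each of them appears at a positive value of $\delta$. So the origin lies in an unbounded component of $V(\omega^\delta)$ for all small $\delta>0$.

It follows that $\theta(\nu+\delta\mu)\to\theta(\nu)$ as $\delta\downarrow0$. For each $\delta>0$, all parameters close enough to the given one have intensity at most $\nu+\delta\mu$. Since $\theta$ is non-increasing in the intensity, it is lower semicontinuous at the given parameter. ∎

## References

[AKN] M. Aizenman, H. Kesten and C. M. Newman, Uniqueness of the infinite cluster and continuity of connectivity functions for short and long range percolation, *Comm. Math. Phys.* 111 (1987), 505–531.

[AT] C. Alves and A. Teixeira, Cylinders' percolation: decoupling and applications, arXiv:2112.10055.

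[BK] R. M. Burton and M. Keane, Density and uniqueness in percolation, *Comm. Math. Phys.* 121 (1989), 501–505.

[GGR] A. Gandolfi, G. Grimmett and L. Russo, On the uniqueness of the infinite cluster in the percolation model, *Comm. Math. Phys.* 114 (1988), 549–552.

[HS] M. R. Hilário and V. Sidoravicius, Bernoulli line percolation, *Stochastic Process. Appl.* 129 (2019); arXiv:1509.06204.

[HST] M. R. Hilário, V. Sidoravicius and A. Teixeira, Cylinders' percolation in three dimensions, *Probab. Theory Related Fields* 163 (2015), 613–642.

[K] Y. Kantor, Three-dimensional percolation with removed lines of sites, *Phys. Rev. B* 33 (1986), 3522–3525.

[LP] G. Last and M. Penrose, *Lectures on the Poisson Process*, Cambridge University Press, 2017.

[MR] R. Meester and R. Roy, Uniqueness of unbounded occupied and vacant components in Boolean models, *Ann. Appl. Probab.* 4 (1994), 933–951.

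[MS] Y. Mu and A. Sapozhnikov, On questions of uniqueness for the vacant set of Wiener sausages and Brownian interlacements, arXiv:2304.09153.

[PS] C. Panagiotis and A. Stauffer, Uniqueness of the infinite cluster for monotone percolation models without insertion tolerance, arXiv:2603.29420.

[T] A. Teixeira, On the uniqueness of the infinite cluster of the vacant set of random interlacements, *Ann. Appl. Probab.* 19 (2009), 454–466.

[TW] J. Tykesson and D. Windisch, Percolation in the vacant set of Poisson cylinders, *Probab. Theory Related Fields* 154 (2012), 165–191.

[vdBK] J. van den Berg and M. Keane, On the continuity of the percolation probability function, *Contemp. Math.* 26 (1984), 61–65.

[W] H. E. Warren, Lower bounds for approximation by nonlinear manifolds, *Trans. Amer. Math. Soc.* 133 (1968), 167–178.
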